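\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qtr}{\Q^{\mathrm{tr}}}
\newcommand{\Qcm}{\Q^{\mathrm{cm}}}
\newcommand{\AAA}{\mathcal A}
\newcommand{\EEE}{\mathcal E}
\newcommand{\KKK}{\mathcal K}
\newcommand{\OOO}{\mathcal O}
\newcommand{\Dol}{\mathrm{Dol}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Loc}{Loc}
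\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Real homotopy types of conjugate complex varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An automorphism of $\C$ preserves the real homotopy type of every complex variety if and only if it fixes every totally real algebraic number. The same criterion holds for the real cohomology algebras of smooth projective varieties, and for the real pro-algebraic completions of their fundamental groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Aut(\C)$ be the group of field automorphisms of $\C$, and let $\Qtr\subset\R$ be the field of totally real algebraic numbers. By a \emph{variety} we mean a reduced separated scheme of finite type over $\C$, with its analytic topology. The \emph{conjugate} of a variety $X$ by $\sigma\in\Aut(\C)$ is
$$
X^\sigma:=X\times_{\Spec\C,\,\sigma}\Spec\C .
$$
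The \emph{real homotopy type} of $X$ is the quasi-isomorphism class of Sullivan's commutative differential graded algebra $\AAA(X):=\AAA_{PL}(X)\otimes\R$. For connected $X$, we write $\varpi_1(X)$ for the \emph{real pro-algebraic completion} of $\pi_1(X)$, that is, the Tannakian group of its finite-dimensional real representations.

Conjugate varieties have isomorphic cohomology algebras over $\C$ and over every $\Z_p$, but Serre~\cite{Serre} found that their fundamental groups can differ. In fact, every element of $\Gal(\overline\Q/\Q)$ other than the identity and complex conjugation changes the fundamental group of some surface~\cite{BCG,GJ}. Shimada~\cite{Shimada} distinguished conjugate varieties by lattices that lie in one genus, and hence become isomorphic over $\R$. Answering a question of Grothendieck, Charles~\cite{Charles} then showed that even the real cohomology algebra can change. Schreieder~\cite{Schreieder} gave simply connected examples.

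We determine exactly which automorphisms have this effect.

\begin{theorem}\label{thm:main}
For $\sigma\in\Aut(\C)$, the following are equivalent.
\begin{itemize}
\item[(a)] $\sigma$ is the identity on $\Qtr$.
\item[(b)] The graded algebras $H^*(X,\R)$ and $H^*(X^\sigma,\R)$ are isomorphic for every smooth projective variety $X$.
\item[(c)] $X$ and $X^\sigma$ have the same real homotopy type for every variety $X$.
\item[(d)] The real group schemes $\varpi_1(X)$ and $\varpi_1(X^\sigma)$ are isomorphic for every connected smooth projective variety $X$.
\end{itemize}
If {\rm (a)} fails, then a single smooth projective surface violates {\rm (b)}, {\rm (c)} and {\rm (d)}.
\end{theorem}

Thus the action of $\Aut(\C)$ on real homotopy types is governed precisely by $\Gal(\Qtr/\Q)$. The main content is that (a) implies the other statements, and no conjecture on algebraic cycles is assumed. When $\sigma$ also fixes $\sqrt{-1}$, the isomorphisms in (b) can be chosen functorially in $X$ and compatibly with Hodge decompositions and cycle classes (Theorem~\ref{thm:natural}). There is also a version with arbitrary semisimple local coefficients (Theorem~\ref{thm:local}).

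The closest positive results known to us concern numerical invariants. The Hodge numbers of a motive with coefficients depend only on the restriction of the complex embedding to the largest CM or totally real subfield; see Deligne--Raghuram \cite[Proposition~3.3.4]{DR} and the ``CM descent'' of Patrikis \cite[\S2.4]{Patrikis}. The principle that a polarization gives rise to a compact group is also classical \cite[\S4]{DM}. Our argument starts from the fact that the Hodge metric on real cohomology, extended \emph{bilinearly}, is given by an algebraic formula. Hence the orthogonal invariants of the cup product are real numbers all of whose conjugates are real. These invariants determine the real algebra, because the orthogonal group is compact.

For (d) we combine this argument with the work of Corlette~\cite{Corlette}, Simpson~\cite{Simpson} and Pridham~\cite{Pridham1,Pridham2}. The necessity of (a) uses a sign invariant of the kind introduced in~\cite{Charles}, together with the construction of nilpotent K\"ahler groups in~\cite{Campana,CT}.

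\section{Euclidean systems}

We put $i:=\sqrt{-1}$ and $\Qcm:=\Qtr(i)$, and
$$
\Gamma:=\Aut(\C/\Q(i)),\qquad \Gamma_0:=\Aut(\C/\Qcm).
$$

\begin{definition}
A \emph{Euclidean system} $\EEE$ consists of a family $(V_\lambda)$ of finite-dimensional real vector spaces with positive-definite inner products, and a family $(t_a)$ of tensors
$$
t_a\in V_{\lambda(a,1)}\otimes\dots\otimes V_{\lambda(a,r(a))}.
$$
Both families may be infinite. By means of the inner products, we regard linear and multilinear maps among the $V_\lambda$ as tensors.

Let $\EEE'=((V'_\lambda),(t'_a))$ be a system with the same indexing. An \emph{isometry} $\EEE\to\EEE'$ is a family of bijective isometries $V_\lambda\to V'_\lambda$ carrying each $t_a$ to $t'_a$. For $\tau\in\Aut(\C)$, a \emph{$\tau$-isometry} is a family of $\tau$-semilinear bijections $s\colon V_\lambda\otimes\C\to V'_\lambda\otimes\C$ carrying each $t_a$ to $t'_a$ and satisfying
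$$
(sx,sy)=\tau((x,y)),
$$
where the inner products are extended $\C$-bilinearly.
\end{definition}

\begin{lemma}\label{lem:orbit}
Let $K$ be a finite product of groups $O(d)$ or $SO(d)$, and let $W$ be a finite direct sum of tensor products of their standard representations, all regarded as defined over $\Q$.
\begin{itemize}
\item[(1)] Two points of $W(\R)$ in the same $K(\C)$-orbit are in the same $K(\R)$-orbit.
\item[(2)] Let $t\in W(\R)$. Suppose that, for every $\tau\in\Gamma$, we are given a point $t^\tau\in W(\R)\cap K(\C)\cdot\tau(t)$. Then $t^\sigma\in K(\R)\cdot t$ for every $\sigma\in\Gamma_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I$ be the ring of $K(\Q)$-invariant polynomials on $W$ with rational coefficients. By the Cayley transform, $K(\Q)$ is dense in $K(\R)$, and hence Zariski dense in $K(\C)$. Therefore the elements of $I$ are $K(\C)$-invariant. Since invariance under $K(\Q)$ is a system of linear equations with rational coefficients, $I\otimes\R$ is the ring of all real $K(\R)$-invariant polynomials. This ring separates the orbits of the compact group $K(\R)$, by the Stone--Weierstrass theorem and averaging. Thus two real points are in the same $K(\R)$-orbit as soon as every $P\in I$ takes the same value on them. This proves (1).

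For (2), let $P\in I$ and $z:=P(t)$. For $\tau\in\Gamma$ we have
$$
\tau(z)=P(\tau(t))=P(t^\tau)\in\R .
$$
Every automorphism of $\C$ is an element of $\Gamma$, possibly followed by complex conjugation. Hence all $\Aut(\C)$-conjugates of $z$ are real. Any two transcendental numbers are conjugate, so $z$ is algebraic, and $z\in\Qtr$. Therefore $P(t^\sigma)=\sigma(z)=P(t)$ for $\sigma\in\Gamma_0$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $\EEE$ be a Euclidean system. Suppose that, for every $\tau\in\Gamma$, we are given a Euclidean system $\EEE^\tau$ and a $\tau$-isometry $\EEE\to\EEE^\tau$. Then $\EEE$ is isometric to $\EEE^\sigma$ for every $\sigma\in\Gamma_0$.
\end{proposition}

\begin{proof}
Write $\EEE^\tau=((V^\tau_\lambda),(t^\tau_a))$, and choose orthonormal bases of all the spaces. Fix finitely many indices $a$. They involve finitely many spaces $V_\lambda$, and the corresponding tensors form real points $t$ and $t^\tau$ of a representation $W$ of $K=\prod O(\dim V_\lambda)$. In coordinates, the $\tau$-isometry has the form $x\mapsto g\cdot\tau(x)$ with $g\in K(\C)$. Hence $t^\tau\in K(\C)\cdot\tau(t)$, and Lemma~\ref{lem:orbit} gives $t^\sigma\in K(\R)\cdot t$.

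Now consider the product, over all $\lambda$, of the spaces of isometries $V_\lambda\to V^\sigma_\lambda$. It is compact by Tychonoff's theorem. For each $a$, the families carrying $t_a$ to $t_a^\sigma$ form a closed subset. We have shown that any finite number of these subsets have a common point, so all of them do.
\end{proof}

\section{Cohomology algebras}\label{sec:coh}

Let $X$ be a connected smooth projective variety of dimension $n$. The Hodge decomposition and GAGA give an isomorphism
$$
H^k(X,\C)\cong\textstyle\bigoplus_{p+q=k}H^q(X,\Omega_X^p),
$$
which is multiplicative and functorial in $X$. Hence base change along $\tau\in\Aut(\C)$ induces a $\tau$-semilinear ring isomorphism
$$
b_\tau\colon H^*(X,\C)\to H^*(X^\tau,\C)
$$
that preserves the bidegree and commutes with pull-backs.

For a line bundle $M$, the algebraic class $d\log(M)\in H^1(X,\Omega^1_X)$ equals $\kappa\,c_1(M)$, where $\kappa=\pm2\pi i$ is a universal constant. We choose $\nu_\tau\in\C$ with $\nu_\tau^2=\tau(\kappa)/\kappa$, and put
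\begin{equation}\label{eq:s}
s_\tau:=\nu_\tau^{\,k}\,b_\tau\quad\text{on }H^k(X,\C).
\end{equation}
Then $s_\tau$ has the properties of $b_\tau$ just listed, and $s_\tau(c_1(M))=c_1(M^\tau)$.

Fix an ample line bundle $L$ on $X$ and a K\"ahler form $\omega$ representing $c_1(L)$. On $X^\tau$ we use $L^\tau$. The class $\omega^n$ spans $H^{2n}(X,\C)$, and its integral is an intersection number, which is unchanged by conjugation. Therefore
\begin{equation}\label{eq:trace}
\int_{X^\tau}s_\tau(\alpha)=\tau\Bigl(\int_X\alpha\Bigr).
\end{equation}
We give $H^k(X,\R)$ the positive-definite inner product $(\alpha,\beta):=\int_X\alpha\wedge*\beta$, computed on harmonic representatives, and extend it $\C$-bilinearly.

\begin{lemma}\label{lem:metric}
If $\tau\in\Gamma$, then $(s_\tau\alpha,s_\tau\beta)=\tau((\alpha,\beta))$ for all $\alpha,\beta\in H^k(X,\C)$.
\end{lemma}

\begin{proof}
Let $J$ act on forms of type $(p,q)$ by $i^{p-q}$. Write $\beta=\sum_r\omega^r\wedge\beta_r$, where $\beta_r$ is primitive of degree $k-2r$ and $r\geq\max(0,k-n)$. Weil's formula for the $\C$-linear star operator \cite[Proposition~1.2.31]{Huybrechts} reads
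\begin{equation}\label{eq:Weil}
*\beta=\sum_r(-1)^{(k-2r)(k-2r+1)/2}\,\frac{r!}{(n-k+r)!}\;\omega^{n-k+r}\wedge J\beta_r .
\end{equation}
Its coefficients are rational. The map $s_\tau$ preserves products and the class of $\omega$, and hence the primitive decomposition. It commutes with $J$ because $\tau(i)=i$. The assertion now follows from \eqref{eq:trace}.
\end{proof}

\begin{theorem}\label{thm:natural}
Let $\sigma\in\Gamma_0$. There exist isomorphisms of graded $\R$-algebras
$$
u_X\colon H^*(X,\R)\to H^*(X^\sigma,\R),
$$
one for each smooth projective variety $X$, with the following properties.
\begin{itemize}
\item[(1)] They commute with pull-backs, Gysin maps and integration.
\item[(2)] The complexification of $u_X$ maps $H^{p,q}(X)$ onto $H^{p,q}(X^\sigma)$.
\item[(3)] We have $u_X([Z])=[Z^\sigma]$ for every algebraic cycle $Z$ on $X$.
\end{itemize}
\end{theorem}

\begin{proof}
It is enough to treat connected varieties. Choose a set of representatives of their isomorphism classes, and an ample line bundle on each representative. Let $\EEE$ be the Euclidean system whose spaces are the $H^k(X,\R)$, for all representatives $X$ and all $k$, and whose tensors are
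\begin{itemize}
\item the units, the cup products and the maps $\int_X$;
\item the maps $f^*$, for all morphisms $f$ between representatives;
\item the real endomorphisms of $H^k(X,\R)$ that act on $H^{p,q}(X)$ by $i(p-q)$.
\end{itemize}
For $\tau\in\Gamma$, define $\EEE^\tau$ in the same way from the conjugate varieties, line bundles and morphisms. By \eqref{eq:trace} and Lemma~\ref{lem:metric}, the maps $s_\tau$ form a $\tau$-isometry $\EEE\to\EEE^\tau$. Proposition~\ref{prop:key} gives an isometry $(u_X)\colon\EEE\to\EEE^\sigma$.

Since $u_X$ commutes with the automorphisms of $X$, it can be transported without ambiguity to every variety isomorphic to $X$. Gysin maps are the adjoints of pull-backs under Poincar\'e duality, so (1) holds. Property (2) follows from the last family of tensors. If $Z\subset X$ is irreducible and $f\colon\widetilde Z\to X$ is a resolution of $Z$, then $[Z]=f_*1$. This proves (3).
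\end{proof}

For smooth projective varieties, the real homotopy type is determined by the cohomology algebra~\cite{DGMS}. To treat arbitrary varieties, we use the functoriality in Theorem~\ref{thm:natural}.

A \emph{pair} $(Y,D)$ is a smooth projective variety $Y$ with a simple normal crossing divisor $D=\bigcup D_l$. A morphism $(Y,D)\to(Y',D')$ is a morphism $f\colon Y\to Y'$ with $f(Y\setminus D)\subset Y'\setminus D'$. Let $j\colon Y\setminus D\to Y$ be the inclusion. Put $D_I:=\bigcap_{l\in I}D_l$, with $D_\emptyset=Y$. The $E_2$-term of the Leray spectral sequence of $j$ is a commutative differential graded algebra
$$
G(Y,D):=\bigoplus_{p,q}H^p(Y,R^qj_*\R)=\bigoplus_{p,I}H^p(D_I,\R).
$$
The following theorem is due to Morgan~\cite{Morgan} for a single pair; see also~\cite{CG}.

\begin{theorem}[Cirici--Horel {\cite[\S8]{CH}}]\label{thm:CH}
The functors $(Y,D)\mapsto\AAA(Y\setminus D)$ and $(Y,D)\mapsto G(Y,D)$, from pairs to commutative differential graded algebras, are connected by a chain of natural quasi-isomorphisms.
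\end{theorem}

\begin{corollary}\label{cor:homotopy}
If $\sigma\in\Gamma_0$, then every variety $X$ has the same real homotopy type as $X^\sigma$.
\end{corollary}

\begin{proof}
Up to combinatorial signs, the product of $G(Y,D)$ is given by restriction to $D_{I\cup I'}$ followed by the cup product when $I\cap I'=\emptyset$, and it is zero otherwise. The differential is a signed sum of Gysin maps.

Let $f\colon(Y,D)\to(Y',D')$ be a morphism, and write $f^*D'_{l'}=\sum_l m_{ll'}D_l$. The matrix $(m_{ll'})$ describes the action of $f$ on $R^1j_*\R$, and $R^qj_*\R=\bigwedge^qR^1j_*\R$. Hence, for $|I|=|I'|$, the component $H^p(D'_{I'},\R)\to H^p(D_I,\R)$ of $G(f)$ is the pull-back multiplied by the $(I,I')$-minor of $(m_{ll'})$. (If this minor is non-zero, then $f(D_I)\subset D'_{I'}$.)

The signs and minors are unchanged by conjugation. Theorem~\ref{thm:natural} therefore gives isomorphisms $G(Y,D)\cong G(Y^\sigma,D^\sigma)$ that are natural in $(Y,D)$.

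By \cite[\S6.2, \S8.1]{Deligne}, there is a simplicial pair $(Y_\bullet,D_\bullet)$ with a proper hypercovering $Y_\bullet\setminus D_\bullet\to X$. By cohomological descent, $\AAA(X)$ is quasi-isomorphic to the Thom--Whitney totalization~\cite{Navarro} of the cosimplicial algebra $\AAA(Y_\bullet\setminus D_\bullet)$. By Theorem~\ref{thm:CH}, it is then quasi-isomorphic to the totalization of $G(Y_\bullet,D_\bullet)$. The same holds for $X^\sigma$ and $G(Y_\bullet^\sigma,D_\bullet^\sigma)$, and these two cosimplicial algebras are isomorphic.
\end{proof}

\section{Local systems}

Let $X$, $L$ and $\omega$ be as in \S\ref{sec:coh}, and fix $x\in X$. We denote by $\Loc(X)$ the tensor category of semisimple real local systems of finite rank on $X$.

Let $(E,\theta)$ be a Higgs bundle with a Hermitian metric $h$, linear in the first variable. Let $\nabla=\partial+\bar\partial$ be the Chern connection and $\theta^*$ the adjoint of $\theta$. We put
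$$
D':=\partial+\theta^*,\qquad D'':=\bar\partial+\theta,\qquad D:=D'+D''.
$$
The metric is \emph{harmonic} if $D$ is flat. Tensor products and duals of harmonic bundles are harmonic, and a harmonic metric for $(E,\theta)$ is also harmonic for $(E,-\theta)$. We denote by $H^k_\Dol(E,\theta)$ the hypercohomology of the complex $(E\otimes\Omega_X^\bullet,\theta)$.

\begin{theorem}[Corlette~\cite{Corlette}, Simpson {\cite[\S\S1--2]{Simpson}}]\label{thm:CS}
\leavevmode
\begin{itemize}
\item[(1)] A Higgs bundle has a harmonic metric if and only if it is polystable with vanishing rational Chern classes. The local system $\Ker D$ is then semisimple. Every semisimple real flat bundle has a Euclidean metric that makes its complexification a harmonic bundle.
\item[(2)] A section of a harmonic bundle is killed by $D$ if and only if it is killed by $D''$. In particular, between harmonic bundles, the morphisms of Higgs bundles are the morphisms of local systems.
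\item[(3)] The Laplacians of $D$, $D'$ and $D''$ are proportional and preserve the primitive decomposition of forms. Harmonic forms identify $H^k(X,\Ker D)$ with $H^k_\Dol(E,\theta)$, compatibly with morphisms and cup products.
\end{itemize}
\end{theorem}

\begin{definition}
A \emph{triple} $\xi=(E,\theta,b)$ consists of a polystable Higgs bundle $(E,\theta)$ with vanishing rational Chern classes, and a non-degenerate symmetric form $b\colon E\otimes E\to\OOO_X$ such that $b(\theta u,v)=b(u,\theta v)$.
\end{definition}

These conditions are algebraic. Hence a triple $\xi$ on $X$ has a conjugate triple $\xi^\tau$ on $X^\tau$. The next lemma is the standard description of real structures in Simpson's correspondence; we prove it in the form that we need.

\begin{lemma}\label{lem:triple}
Every triple $\xi$ has a harmonic metric $h$ and a real form $V(\xi)$ of the local system $\Ker D$ on which $h$ and $b$ coincide. However these are chosen, every object of $\Loc(X)$ is isomorphic to some $V(\xi)$.
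\end{lemma}

\begin{proof}
Let $h_0$ be any harmonic metric. The form $b$ is a morphism of Higgs bundles $(E,\theta)\to(E^\vee,{}^t\theta)$, and both sides are harmonic. By Theorem~\ref{thm:CS}(2), $b$ is killed by $D'$ and $D''$. Separating types, we see that $b$ is $\nabla$-parallel and that $\theta^*$ is also $b$-symmetric.

Define an antilinear automorphism $\varphi$ of $E$ by $b(u,v)=h_0(u,\varphi v)$. It is $\nabla$-parallel, and for each tangent vector $Z$ of type $(1,0)$ we have
$$
\varphi\circ\theta_Z=(\theta_Z)^*\circ\varphi,\qquad \varphi\circ(\theta_Z)^*=\theta_Z\circ\varphi .
$$
Hence $\varphi$ commutes with $D$, and $\varphi^2$ commutes with $\nabla$, $\theta$ and $\theta^*$. The symmetry of $b$ gives $h_0(u,\varphi^2v)=h_0(\varphi v,\varphi u)$, so $\varphi^2$ is self-adjoint and positive. Its positive square root $\rho$ commutes with $\nabla$, $\theta$, $\theta^*$ and $\varphi$.

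Therefore $h(u,v):=h_0(u,\rho v)$ is a harmonic metric with the same $D$. The map $c:=\rho^{-1}\varphi$ is a $D$-flat antilinear involution, and $b(u,v)=h(u,cv)$. We take for $V(\xi)$ the local system of flat sections fixed by $c$.

Conversely, let $V\in\Loc(X)$ be given the metric of Theorem~\ref{thm:CS}(1), and let $b$ be the $\C$-bilinear extension of this metric. The flat connection is the sum of an orthogonal connection and a symmetric $1$-form, which complexify to $\nabla$ and $\theta+\theta^*$. Thus $b$ is holomorphic and $\theta$ is $b$-symmetric, and we obtain a triple $\xi$. By Theorem~\ref{thm:CS}(2), we have $V(\xi)\otimes\C\cong V\otimes\C$. Hence $V(\xi)\cong V$ by the Noether--Deuring theorem.
\end{proof}

\begin{theorem}\label{thm:local}
Let $\sigma\in\Gamma_0$. There exist an $\R$-linear tensor equivalence
$$
\Psi\colon\Loc(X)\to\Loc(X^\sigma)
$$
compatible with the fiber functors at $x$ and $x^\sigma$, and isomorphisms $H^*(X,V)\cong H^*(X^\sigma,\Psi V)$ that are natural in $V$ and compatible with cup products.
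\end{theorem}

\begin{proof}
Choose a set of representatives $\xi$ of the isomorphism classes of triples on $X$. For each $\xi$ and each $\tau\in\Gamma$, choose a metric and a real form $V(\xi^\tau)$ as in Lemma~\ref{lem:triple}. For a word $w=(\xi_1,\dots,\xi_l)$ with $l\geq0$, let $(E_w,\theta_w,b_w)$ be the tensor product of its letters, and put
$$
V_w:=V(\xi_1)\otimes\dots\otimes V(\xi_l),\qquad V_w^\tau:=V(\xi_1^\tau)\otimes\dots\otimes V(\xi_l^\tau),
$$
with the product metrics.

We form a Euclidean system $\EEE$ with the following spaces:
\begin{itemize}
\item the fibers $V_{w,x}$;
\item the spaces $\Hom(V_w,V_{w'})$, with the inner product induced from that of $\Hom(V_{w,x},V_{w',x})$;
\item the spaces $H^k(X,V_w)$, with the $L^2$ inner product of harmonic forms.
\end{itemize}
Its tensors are the units in $V_{\emptyset,x}$ and $H^0(X,V_\emptyset)$, the identifications $V_{w,x}\otimes V_{w',x}\to V_{ww',x}$, the cup products, and the actions of $\Hom(V_w,V_{w'})$ on fibers and on cohomology. We define $\EEE^\tau$ in the same way from the $V_w^\tau$.

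By Theorem~\ref{thm:CS}, the complexifications of the three kinds of spaces are the fibers $E_{w,x}$, the spaces of morphisms of Higgs bundles, and the groups $H^k_\Dol(E_w,\theta_w)$. All of these are algebraic. Base change along $\tau$, multiplied by $\nu_\tau^{\,k}$ on $H^k$ as in \eqref{eq:s}, therefore gives $\tau$-semilinear bijections that preserve all the tensors. They also preserve the bilinear forms on the first two kinds of spaces, because these forms are induced by the $b_{w,x}$.

It remains to consider the bilinear form on $H^k_\Dol(E_w,\theta_w)$. We drop $w$ from the notation. On harmonic representatives, the form is $\int_Xb(\alpha\wedge*\beta)$, where $*\beta$ is given by \eqref{eq:Weil}. The forms $\beta_r$ are harmonic. Their classes are the primitive components of the class of $\beta$, and are thus determined by the cup product with $c_1(L)$. The identity
$$
J\circ(\bar\partial+\theta)=-i\,(\bar\partial-\theta)\circ J
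$$
shows that $J$ induces a map $H^j_\Dol(E,\theta)\to H^j_\Dol(E,-\theta)$. This map is $i^{-j}$ times the map induced by multiplication by $(-1)^p$ on $E\otimes\Omega^p_X$. It therefore commutes with base change along $\tau\in\Gamma$. Finally, $b$ is a morphism of Higgs bundles $(E,\theta)\otimes(E,-\theta)\to(\OOO_X,0)$. Hence it induces an algebraic pairing
$$
H^k_\Dol(E,\theta)\times H^{2n-k}_\Dol(E,-\theta)\to H^n(X,\Omega_X^n),
$$
and $(\alpha,\beta)$ is the integral of the value of this pairing on the classes of $\alpha$ and $*\beta$. By \eqref{eq:trace} and \eqref{eq:Weil}, the bilinear form is preserved.

We have thus constructed $\tau$-isometries $\EEE\to\EEE^\tau$, and Proposition~\ref{prop:key} gives an isometry $\EEE\to\EEE^\sigma$. Its components $V_{w,x}\to V^\sigma_{w,x^\sigma}$ are compatible with tensor products. They carry the subspace $\Hom(V_w,V_{w'})$ of $\Hom(V_{w,x},V_{w',x})$ onto $\Hom(V^\sigma_w,V^\sigma_{w'})$, inducing the corresponding component of the isometry. Compositions, tensor products and symmetries can be computed on fibers. Therefore $V_w\mapsto V_w^\sigma$ defines a fully faithful tensor functor compatible with the fiber functors.

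By Lemma~\ref{lem:triple}, every object of $\Loc(X)$ is isomorphic to some $V_w$. Every triple on $X^\sigma$ is the conjugate of a triple on $X$, so every object of $\Loc(X^\sigma)$ is isomorphic to some $V_w^\sigma$. We obtain the equivalence $\Psi$. The remaining components of the isometry are the required isomorphisms on cohomology.
\end{proof}

Let $R_X$ be the Tannakian group of $\Loc(X)$ at $x$, which is the reductive quotient of $\varpi_1(X)$. By left translation, the coordinate ring of $R_X$ defines a direct sum $\mathbb O_X$ of objects of $\Loc(X)$. It is a local system of algebras, on which $R_X$ acts by right translation.

\begin{theorem}[Pridham {\cite[\S6]{Pridham1}, \cite[Theorem~5.5]{Pridham2}}]\label{thm:Pridham}
The real pro-algebraic homotopy type of $X$ is formal, and hence is determined by $R_X$ and the $R_X$-equivariant algebra $H^*(X,\mathbb O_X)$. In particular,
$$
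\varpi_1(X)\cong\exp(\mathfrak u)\rtimes R_X,
$$
where $\mathfrak u$ is the pro-nilpotent Lie algebra with generators $H^1(X,\mathbb O_X)^\vee$ and with quadratic relations dual to the cup product into $H^2(X,\mathbb O_X)$.
\end{theorem}

\begin{corollary}\label{cor:pi}
If $\sigma\in\Gamma_0$, then $X$ and $X^\sigma$ have the same real pro-algebraic homotopy type, and $\varpi_1(X)\cong\varpi_1(X^\sigma)$.
\end{corollary}

\begin{proof}
The equivalence $\Psi$ induces an isomorphism $R_X\cong R_{X^\sigma}$. It carries $\mathbb O_X$, with its product and its right translation coaction, to $\mathbb O_{X^\sigma}$. Since $X$ is compact, cohomology commutes with direct sums. Theorem~\ref{thm:local} therefore gives an equivariant isomorphism of algebras $H^*(X,\mathbb O_X)\cong H^*(X^\sigma,\mathbb O_{X^\sigma})$, and Theorem~\ref{thm:Pridham} applies.
\end{proof}

\section{Complex multiplication and nilpotent quotients}

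In this section, we fix $\sigma\in\Aut(\C)$ that is \emph{not} the identity on $\Qtr$. For a connected smooth projective variety $S$, we put
$$
\KKK(S):=\Ker\bigl(\textstyle\bigwedge^2H^1(S,\R)\to H^2(S,\R)\bigr),
$$
and regard it as a space of alternating forms on $H_1(S,\R)$. We shall construct a surface for which this space is changed by $\sigma$.

\begin{lemma}\label{lem:CM}
There exist an abelian variety $A$ and ample line bundles $L_0,\dots,L_4$ on $A$ with the following property. Put $\omega_j:=c_1(L_j)$ and $\omega_j^\sigma:=c_1(L_j^\sigma)$. Then no linear isomorphism $g\colon H_1(A,\R)\to H_1(A^\sigma,\R)$ satisfies $g^*\omega_j^\sigma\in\R\,\omega_j$ for all $j$.
\end{lemma}

\begin{proof}
Choose a totally real Galois number field $F\subset\R$ of degree at least $3$ with $\sigma|_F\neq\mathrm{id}$, and put $E:=F(i)$. For an embedding $v\colon F\to\R$, we put $\varepsilon(v):=-1$ if $v=\mathrm{id}$, and $\varepsilon(v):=1$ otherwise. Let $\Phi$ be the CM type consisting of the embeddings $\phi\colon E\to\C$ with $\phi(i)=\varepsilon(\phi|_F)\,i$.

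Let $B$ be an abelian variety with complex multiplication of type $\Phi$ by the ring of integers $\OOO_E$. Give it a polarization whose Rosati involution is complex conjugation on $E$. We put $A:=B\times B$, and let $L_0$ be the product polarization. The ring $M_2(\OOO_E)$ acts on $A$ and on $A^\sigma$. We denote by $\iota$ the action of the scalar matrix $i\in E$.

The space $H_1(A,\R)$ is the direct sum of the eigenspaces of $F$, indexed by the embeddings $v$. On the $v$-eigenspace, $\iota$ is $\varepsilon(v)$ times the complex structure of $A$. By the Riemann relations, the quadratic form $\omega_0(y,\iota y)$ is definite on this eigenspace, and its sign is $\varepsilon(v)$ up to a factor independent of $v$. Thus $v=\mathrm{id}$ is the unique embedding whose sign differs from all the others. Since $B^\sigma$ has type $\sigma\circ\Phi$, the corresponding embedding for $A^\sigma$ is $\sigma|_F$. Consequently,
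\begin{equation}\label{eq:nog}
\text{no $E$-linear isomorphism $g$ satisfies $g^*\omega_0^\sigma\in\R\,\omega_0$.}
\end{equation}

Let $\gamma$ be an algebraic integer generating $F$, and consider the Hermitian matrices
$$
a_1:=\begin{bmatrix}\gamma&0\\0&\gamma\end{bmatrix},\quad
a_2:=\begin{bmatrix}0&1\\1&0\end{bmatrix},\quad
a_3:=\begin{bmatrix}0&-i\\i&0\end{bmatrix},\quad
a_4:=\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
$$
They are self-adjoint for $\omega_0$. Hence, for a large integer $N$, the form
$$
\omega_j(y,z):=\omega_0(y,(N+a_j)z)\qquad(1\leq j\leq4)
$$
is the class of an ample line bundle $L_j$. This identity expresses an equality of homomorphisms $A\to A^\vee$, so it also holds on $A^\sigma$. Since $H_1(A,\Q)$ and $H_1(A^\sigma,\Q)$ are both isomorphic to $E^2$ as $M_2(E)$-modules, $N+a_j$ has the same trace on them. We take $N$ so large that these traces are non-zero.

Suppose that $g^*\omega_j^\sigma=c_j\omega_j$ for all $j$. Then $c_0\neq0$ and
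$$
g^{-1}\circ(N+a_j)\circ g=(c_j/c_0)(N+a_j).
$$
Taking traces gives $c_j=c_0$. Hence $g$ commutes with $a_1$ and with $a_2a_3a_4=\iota$. Thus $g$ is $E$-linear, contrary to \eqref{eq:nog}.
\end{proof}

The following construction is the one used in \cite{Campana,CT}.

\begin{lemma}\label{lem:join}
Let $Y\subset\PP^a$ and $Z\subset\PP^b$ be connected smooth projective surfaces with hyperplane classes $h_Y$ and $h_Z$. There exist a connected smooth projective surface $S$ and a morphism $f\colon S\to Y\times Z$ such that $S\to Y$ is finite, $f^*$ is bijective on $H^1(-,\R)$, and the kernel of $f^*$ on $H^2(-,\R)$ is spanned by $h_Y-h_Z$.
\end{lemma}

\begin{proof}
Let $U\subset\PP^{a+b+1}$ be the set of points $[y:z]$ with $y\neq0$, $z\neq0$, $[y]\in Y$ and $[z]\in Z$. It is a $\C^\times$-bundle over $Y\times Z$ with Chern class $\pm(h_Y-h_Z)\neq0$. By the Gysin sequence, the pull-back to $U$ is bijective on $H^1$ and has kernel $\R\,(h_Y-h_Z)$ on $H^2$.

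The variety $U$ is smooth of dimension $5$, and its boundary $Y\cup Z$ has dimension $2$. A general linear subspace of codimension $3$ therefore misses the boundary and cuts out a smooth projective surface $S\subset U$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part~II, \S1.2]{GM}, the pair $(U,S)$ is $2$-connected. Hence $S$ is connected, and restriction to $S$ is bijective on $H^1$ and injective on $H^2$. Finally, $S\to Y$ pulls $\OOO_Y(1)$ back to the ample bundle $\OOO_S(1)$, so it is finite.
\end{proof}

\begin{proposition}\label{prop:surface}
There exists a connected smooth projective surface $S$ such that no linear isomorphism $g\colon H_1(S,\R)\to H_1(S^\sigma,\R)$ satisfies $g^*\KKK(S^\sigma)=\KKK(S)$.
\end{proposition}

\begin{proof}
Let $A$ and $L_j$ be as in Lemma~\ref{lem:CM}, and put $d:=\dim_\R A$. For $0\leq j\leq4$, choose a projectively embedded abelian variety $A_j$ of real dimension $2^{j+1}d$, with hyperplane class $\mu_j$. Let $Z_j\subset A_j$ be a general linear section of dimension $2$. Let $S_{-1}\subset A$ be a surface obtained in the same way. For each of these surfaces, restriction from the abelian variety is bijective on $H^1$ and injective on $H^2$.

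We construct surfaces $S_0,\dots,S_4$, each finite over $A$, by induction. Embed $S_{j-1}$ by the pull-back of a suitable power $L_j^{\otimes n_j}$, and let $S_j$ be the surface given by Lemma~\ref{lem:join} for $S_{j-1}$ and $Z_j$. We put $S:=S_4$. By the K\"unneth formula and induction, the morphism
$$
S\to A\times A_0\times\dots\times A_4
$$
is bijective on $H^1$, and its kernel on $H^2$ is spanned by the five classes $\eta_j:=n_j\omega_j-\mu_j$. Thus, with $V:=H_1(A,\R)$ and $V_j:=H_1(A_j,\R)$, we have
$$
H_1(S,\R)=V\oplus V_0\oplus\dots\oplus V_4,\qquad \KKK(S)=\textstyle\bigoplus_j\R\,\eta_j .
$$
The maps $s_\sigma$ of \eqref{eq:s} commute with pull-backs and preserve first Chern classes. Hence the same description holds for $S^\sigma$, with the conjugate classes $\eta_j^\sigma$.

Let $\eta=\sum c_j\eta_j$, and put $T:=\{j\mid c_j\neq0\}$. Since $\eta$ is block diagonal, its rank lies between $\sum_{j\in T}2^{j+1}d$ and $d+\sum_{j\in T}2^{j+1}d$. Hence the rank determines $T$. It follows that an isomorphism $g$ as in the statement satisfies $g^*\eta_j^\sigma\in\R\,\eta_j$ for each $j$.

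The radical of $\eta_k$ is $\bigoplus_{l\neq k}V_l$. Therefore $V_j$ is the intersection of the radicals of the $\eta_k$ with $k\neq j$, and
$$
V=\{\,y\in H_1(S,\R)\mid\eta_j(y,V_j)=0\text{ for all }j\,\}.
$$
Hence $g$ maps $H_1(A,\R)$ onto $H_1(A^\sigma,\R)$. Since $\eta_j|_V=n_j\omega_j$, this contradicts Lemma~\ref{lem:CM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma\in\Aut(\C)$ now be arbitrary. Suppose that (a) holds. Composing $\sigma$ with complex conjugation does not change the homeomorphism type of $X^\sigma$, so we may assume that $\sigma\in\Gamma_0$. Then (b), (c) and (d) follow from Theorem~\ref{thm:natural} and Corollaries~\ref{cor:homotopy} and~\ref{cor:pi}.

Suppose that (a) fails, and let $S$ be as in Proposition~\ref{prop:surface}. Then $H^*(S,\R)\not\cong H^*(S^\sigma,\R)$, so $S$ violates (b) and (c). The maximal pro-unipotent quotient of $\varpi_1(S)$ is the real Malcev completion of $\pi_1(S)$. Let $\mathfrak g$ be its Lie algebra. Then $\mathfrak g/[\mathfrak g,\mathfrak g]=H_1(S,\R)$, and $\KKK(S)$ is the image of the dual of the bracket
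$$
\textstyle\bigwedge^2H_1(S,\R)\to[\mathfrak g,\mathfrak g]/[\mathfrak g,[\mathfrak g,\mathfrak g]]
$$
(see \cite[Chapter~3]{ABCKT}). Hence $S$ also violates (d).
\end{proof}

\begin{remark}
When (a) fails, (b) also fails for a simply connected variety. Embed $S$ in $\PP^5$, and let $X$ be the blow-up of $\PP^5$ along $S$. The blow-up formula identifies $H^3(X,\R)$ with $H^1(S,\R)$, and $H^2(S,\R)$ with a direct summand of $H^6(X,\R)$. Under these identifications, the cup products agree up to sign. Hence $H^*(X,\R)$ determines $\KKK(S)$.
\end{remark}

\section{Applications}

We first bound the number of real homotopy types among the conjugates of a given variety.

\begin{corollary}
Let $X$ be a reduced separated scheme of finite type over a finitely generated field $k\supset\Q$. Let $k_0$ be the largest totally real number field in $k$. Two embeddings $k\to\C$ that agree on $k_0$ give complex varieties with the same real homotopy type. In particular, at most $[k_0:\Q]$ real homotopy types occur.
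\end{corollary}

\begin{proof}
Let $e_1$ and $e_2$ be the embeddings. Since $\Qtr/\Q$ is Galois, $e_j(k)$ and $\Qtr$ are linearly disjoint over their intersection $e_j(k_0)$. Hence $e_2\circ e_1^{-1}$ extends to an isomorphism $e_1(k)\Qtr\to e_2(k)\Qtr$ that is the identity on $\Qtr$. These fields are countable, so it extends further to an automorphism of $\C$. Theorem~\ref{thm:main} applies.
\end{proof}

For example, if $k$ is a number field of prime degree that is not totally real, then the real homotopy type of a variety over $k$ is independent of the embedding.

The transcendental lattices of conjugate surfaces lie in one genus \cite[Proposition~3.5]{Shimada}. We can now say when the same holds for the whole cohomology ring. Two graded rings, finitely generated over $\Z$ as modules, are said to be in the same \emph{genus} if they become isomorphic over $\R$ and over every $\Z_p$.

\begin{corollary}\label{cor:genus}
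The rings $H^*(X,\Z)$ and $H^*(X^\sigma,\Z)$ are in the same genus for every variety $X$ if and only if $\sigma$ is the identity on $\Qtr$.
\end{corollary}

\begin{proof}
Over $\Z_p$, they are isomorphic for every $\sigma$, by Artin's comparison with \'etale cohomology. Over $\R$, we apply Theorem~\ref{thm:main}.
\end{proof}

The next consequence concerns K\"ahler classes, which need not be algebraic.

\begin{corollary}
For $\sigma\in\Gamma_0$, the isomorphism $u_X$ of Theorem~\ref{thm:natural} maps the K\"ahler cone of $X$ onto that of $X^\sigma$.
\end{corollary}

\begin{proof}
By Demailly--P\u aun~\cite{DP}, the K\"ahler cone is a connected component of the set of real $(1,1)$-classes $\alpha$ such that $\int_Z\alpha^{\dim Z}>0$ for every irreducible subvariety $Z$. The map $u_X$ identifies these sets for $X$ and $X^\sigma$, and it sends an ample class to an ample class.
\end{proof}

Finally, the real cohomology algebras of all the conjugates of $X$ are the real completions of a single algebra.

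\begin{theorem}
Let $X$ be a connected smooth projective variety. There exist a totally real number field $F\subset\R$ and a graded $F$-algebra $H$ such that
$$
H^*(X^\tau,\R)\cong H\otimes_{F,\tau}\R\qquad\text{for every }\tau\in\Aut(\C).
$$
\end{theorem}

\begin{proof}
Composing with complex conjugation, we may restrict ourselves to $\tau\in\Gamma$. Let $t$ and $t^\tau$ be the structure constants of $H^*(X,\R)$ and $H^*(X^\tau,\R)$ in homogeneous orthonormal bases. Put $K:=\prod_kSO(\dim H^k(X,\R))$. By Lemma~\ref{lem:metric}, we have $t^\tau\in K(\C)\cdot\tau(t)$, after changing the signs of some basis vectors of $H^*(X^\tau,\R)$ if necessary.

The orbit $\Omega:=K(\C)\cdot t$ is a smooth irreducible variety. It is stable under complex conjugation, and under $\Gamma_0$ by Lemma~\ref{lem:orbit}(2). Hence it is stable under $\Aut(\C/\Qtr)$, and is defined over a totally real number field $F_0$. Every real embedding of $F_0$ is induced by some $\tau\in\Gamma$, and $\tau(\Omega)$ contains the real point $t^\tau$.

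By Moret-Bailly~\cite{MB}, a smooth geometrically irreducible variety over $F_0$ with a point at every real place has a point over a totally real finite extension $F$. Let $t_0\in\Omega(F)$ be such a point, and let $H$ be the graded $F$-algebra with structure constants $t_0$. The points $\tau(t_0)$ and $t^\tau$ are real and lie in the same $K(\C)$-orbit. By Lemma~\ref{lem:orbit}(1), they define isomorphic real algebras.
\end{proof}

\begin{remark}
We do not know whether condition (a) of Theorem~\ref{thm:main} implies that $H^*(X,\Q)\cong H^*(X^\sigma,\Q)$. By Corollary~\ref{cor:genus}, these algebras are then isomorphic over every completion of $\Q$. The only remaining obstruction is a failure of the Hasse principle for torsors under their automorphism group.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABCKT}
J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick, and D.~Toledo.
\emph{Fundamental groups of compact K\"ahler manifolds}.
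Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem{BCG}
I.~Bauer, F.~Catanese, and F.~Grunewald.
Faithful actions of the absolute Galois group on connected components of moduli spaces.
\emph{Invent. Math.}, 199:859--888, 2015.

\bibitem{Campana}
F.~Campana.
Remarques sur les groupes de K\"ahler nilpotents.
\emph{Ann. Sci. \'Ecole Norm. Sup.}, 28:307--316, 1995.

\bibitem{CT}
J.~Carlson and D.~Toledo.
Quadratic presentations and nilpotent K\"ahler groups.
\emph{J. Geom. Anal.}, 5, 1995.

\bibitem{Charles}
F.~Charles.
Conjugate varieties with distinct real cohomology algebras.
\emph{J. Reine Angew. Math.}, 630:125--139, 2009.

\bibitem{CG}
J.~Cirici and F.~Guill\'en.
$E_1$-formality of complex algebraic varieties.
\emph{Algebr. Geom. Topol.}, 14:3049--3079, 2014.

\bibitem{CH}
J.~Cirici and G.~Horel.
Mixed Hodge structures and formality of symmetric monoidal functors.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 53:1071--1104, 2020.

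\bibitem{Corlette}
K.~Corlette.
Flat $G$-bundles with canonical metrics.
\emph{J. Differential Geom.}, 28:361--382, 1988.

\bibitem{Deligne}
P.~Deligne.
Th\'eorie de Hodge, III.
\emph{Publ. Math. IH\'ES}, 44:5--77, 1974.

\bibitem{DGMS}
P.~Deligne, P.~Griffiths, J.~Morgan, and D.~Sullivan.
Real homotopy theory of K\"ahler manifolds.
\emph{Invent. Math.}, 29:245--274, 1975.

\bibitem{DM}
P.~Deligne and J.~S. Milne.
Tannakian categories.
In \emph{Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem{DR}
P.~Deligne and A.~Raghuram.
Motives, periods, and functoriality.
arXiv:2403.03342.

\bibitem{DP}
J.-P. Demailly and M.~P\u aun.
Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold.
\emph{Ann. of Math.}, 159:1247--1274, 2004.

\bibitem{GJ}
G.~Gonz\'alez-Diez and A.~Jaikin-Zapirain.
The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces.
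\emph{Proc. Lond. Math. Soc.}, 111:775--796, 2015.

\bibitem{GM}
M.~Goresky and R.~MacPherson.
\emph{Stratified Morse theory}.
Springer, 1988.

\bibitem{Huybrechts}
D.~Huybrechts.
\emph{Complex geometry: an introduction}.
Springer, 2005.

\bibitem{MB}
L.~Moret-Bailly.
Groupes de Picard et probl\`emes de Skolem, II.
\emph{Ann. Sci. \'Ecole Norm. Sup.}, 22:181--194, 1989.

\bibitem{Morgan}
J.~Morgan.
The algebraic topology of smooth algebraic varieties.
\emph{Publ. Math. IH\'ES}, 48:137--204, 1978.

\bibitem{Navarro}
V.~Navarro Aznar.
Sur la th\'eorie de Hodge--Deligne.
\emph{Invent. Math.}, 90:11--76, 1987.

\bibitem{Patrikis}
S.~Patrikis.
Variations on a theorem of Tate.
\emph{Mem. Amer. Math. Soc.}, 258, 2019.

\bibitem{Pridham1}
J.~P. Pridham.
The pro-unipotent radical of the pro-algebraic fundamental group of a compact K\"ahler manifold.
\emph{Ann. Fac. Sci. Toulouse Math.}, 16:147--178, 2007.

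\bibitem{Pridham2}
J.~P. Pridham.
Pro-algebraic homotopy types.
\emph{Proc. Lond. Math. Soc.}, 97:273--338, 2008.

\bibitem{Schreieder}
S.~Schreieder.
Multiplicative sub-Hodge structures of conjugate varieties.
\emph{Forum Math. Sigma}, 2:e1, 2014.

\bibitem{Serre}
J.-P. Serre.
Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes.
\emph{C. R. Acad. Sci. Paris}, 258:4194--4196, 1964.

\bibitem{Shimada}
I.~Shimada.
Non-homeomorphic conjugate complex varieties.
arXiv preprint, January 2007.

\bibitem{Simpson}
C.~Simpson.
Higgs bundles and local systems.
\emph{Publ. Math. IH\'ES}, 75:5--95, 1992.

\end{thebibliography}

\end{document}
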